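\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}

\title{Carleson's theorem along nested rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the partial sums of a multiple Fourier series over any
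increasing, exhausting sequence of rectangles converge almost everywhere for
every function in $L^p$, $p>1$. This carries Tevzadze's theorem of 1970 below
$L^2$, and includes the parabolic sums $S_{N,N^2}$. We prove the same for
multiple Walsh series, and in particular for their square partial sums. The
trigonometric result is a case of a maximal theorem for nested polyhedra with
finitely many fixed normals, which also gives weighted, mixed norm and
variational estimates, and a distributional inequality of Hunt's type. The
proof adds one face at a time, by iterating a localized one-parameter estimate
for $\ell^\infty$-valued functions. No product theory is used.
\end{abstract}

\maketitle

\section{Introduction}

This article has two aims. The first is to extend the theorem of Carleson
\cite{Car} and Hunt \cite{Hunt} to the partial sums of a multiple Fourier
series over an arbitrary \emph{increasing} sequence of rectangles. Some
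restriction on the rectangles is needed, as Fefferman \cite{FefDiv} found a
continuous function on $\T^2$ whose unrestricted rectangular sums diverge
everywhere. Tevzadze \cite{Tev} showed that nestedness suffices for functions
in $L^2$. We show that it suffices in $L^p$ for all $p>1$.

\begin{corollary}[Nested rectangles]\label{cortrig}
Let $N_1,\dots,N_d:\N\to\N$ be nondecreasing. For $f\in L^1(\T^d)$ set
\[
s_kf(x)=\sum_{|\xi_1|\le N_1(k),\dots,|\xi_d|\le N_d(k)}
\widehat f(\xi)\e^{2\pi i\xi\cdot x},\qquad s^*f=\sup_k|s_kf|.
\]
Then, with constants independent of the sequences $N_j$,
\begin{equation}\label{torus}
\begin{split}
&\|s^*f\|_p\le C_{p,d}\|f\|_p,\qquad 1<p<\infty,\\
&\|s^*f\|_1\le C_d+C_d\int|f|\log^{2d}(\e+|f|).
\end{split}
\end{equation}
If $\min_jN_j(k)\to\infty$, then $s_kf\to f$ almost everywhere for all
$f\in L(\log L)^{2d}$, and hence for all $f\in L^p$ with $p>1$.
\end{corollary}

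For $p<2$, convergence was known for dilates of a fixed rectangle or polygon,
by Fefferman \cite{FefConv} and Sj\"olin \cite{Sj71}, and for double series in
which one side is lacunary \cite{Sj71}. The arguments of \cite{FefConv,Tev} cut
the frequency plane along the path of the corners, and apply the
one-dimensional theorem to each piece. When the path is curved, this cut is
unbounded on $L^p$ for $p\ne2$, by the argument of \cite{FefBall}. The model
case $(N_1,N_2)=(k,k^2)$ has been studied by Prestini, see for instance
\cite{Pre83,Pre06}. As far as we know, it has remained open for every $1<p<2$.
We do not claim that the Orlicz class in Corollary \ref{cortrig} is optimal.
Larger classes are known for cubes \cite{Ant}, and for $d=1$ see the recent
preprint \cite{OAI}.

The second aim is the analogous theorem for the Walsh system. There the
obstruction already appears for squares.

Our vector-valued viewpoint comes from the work of Di Plinio and Ou \cite{DPO} on multilinear
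multipliers. They reach multi-parameter estimates by iterating a one-parameter
theorem for Banach-valued functions. That theorem is in turn proved locally, in
the outer measure language of \cite{DT}: one covers by tents, and estimates each
tent away from a level set of the maximal function of the norm. Our covering
argument can be phrased in similar terms. The Banach space that arises here is $\ell^\infty$, however, which is
not UMD. Thus neither the theorems of \cite{DPO} nor the vector-valued Carleson
theorems of \cite{HL,AU,DP26,CJOW} apply to it.

\subsection{Chains of polyhedra}
Our main result is Theorem \ref{main} in Section \ref{SecMain}. It concerns the
partial Fourier integrals $S_{P_k}f$ over sets $P_k\subset\R^d$ bounded by $n$
hyperplanes, which keep their directions and move outwards at unrelated speeds.
The maximal operator $\sup_k|S_{P_k}f|$ is bounded on $L^p(w)$ whenever $w$ is
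an $A_p$ weight along the $n$ normal directions. It also satisfies an $n$-fold
version of Hunt's distributional inequality. Besides Corollary \ref{cortrig},
this gives the following estimates, in which $\Var_r$ denotes $r$-variation.

\begin{corollary}\label{cormixed}
Let $R_1\subset R_2\subset\cdots$ be axis-parallel rectangles in $\R^d$. For
Schwartz functions $f$, and uniformly in the rectangles,
\begin{align*}
&\big\|\sup_k|S_{R_k}f|\big\|_{X}\lesssim\|f\|_{X},
&&X=L^{p_1}_{x_1}\cdots L^{p_d}_{x_d},\quad 1<p_j<\infty,\\
&\big\|\Var_r(k\mapsto S_{R_k}f)\big\|_p\lesssim\|f\|_p,
&&1<p<\infty,\quad r>\max(p,p').
\end{align*}
\end{corollary}

For $p\le 2$ this is the same range of $r$ as in the one-dimensional theorem of
Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW}.

\subsection{Multiple Walsh series}
The one-dimensional Walsh theorem is due to Billard \cite{Bil} and Sj\"olin
\cite{Sj69}. The square sums of a double Walsh series converge almost everywhere
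for $f\in L^2$, see \cite{SWS}. The diagonal cut is unavailable below $L^2$,
where the triangular sums may even diverge \cite{Har}. To our knowledge, the
convergence of square sums for $1<p<2$ has been open as well. It is the case
$N_1=N_2=k$ of the next statement.

\begin{corollary}\label{corwalsh}
The conclusions of Corollary \ref{cortrig} hold on $[0,1)^d$ for the partial
sums of the multiple Walsh--Paley series over the rectangles
$\prod_j[0,N_j(k))$.
\end{corollary}

\subsection*{The use of nestedness}
We keep the classical cut $f=\sum_j f_j$, but never estimate the pieces outside
$L^2$. They only serve to tell us which partial sums must be examined.

Let the index vary continuously. If a partial sum is large at $x$, then on its
way up from zero it makes a jump during which it is already large. This forces
a jump in the one-dimensional partial integrals of some $f_j$. By \cite{OSTTW},
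such jumps are covered by few time-frequency tiles. Each tile provides a short
list of indices, one of which falls \emph{inside} the jump. At that index, the
partial sum of the original function $f$ is essentially a local Hilbert
transform of a partial sum with one face fewer. It is therefore large only with
exponentially small probability.

Selecting disjoint tiles goes back to \cite{Fef73}, and we know the device of
playing exponential decay against a union bound from \cite{GHS}. The new step
is the choice of an index inside the jump.

\subsection*{Structure}
Section \ref{SecVar} records notation and two known inequalities. Section
\ref{SecModel} states the one-parameter estimate, Proposition \ref{model}. The
main theorems are stated in Sections \ref{SecMain} and \ref{SecWalsh}, where the
corollaries are derived. Sections \ref{SecOM} and \ref{SecLoc} contain the
covering lemma and the local estimates, which are combined in Section
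\ref{SecPfModel}. The iteration is carried out in Section \ref{SecPfMain}, and
the Walsh case in Section \ref{SecPfWalsh}.

\section{Variation norms and one-parameter inequalities}\label{SecVar}

We write $\widehat f(\xi)=\int f(x)\e^{-2\pi ix\cdot\xi}\dd x$, and $S_P$ for
the Fourier multiplier with symbol $\one_P$. On the line,
$S_\xi=S_{(-\infty,\xi]}$. Let $\A$ be the class of functions on $\R$ whose
Fourier transform lies in $L^1\cap L^2$. They are defined at every point by
Fourier inversion.

The symbol $|E|$ stands for Lebesgue outer measure, $aI$ for the concentric
dilate of an interval, and $\M$ for the uncentered Hardy--Littlewood maximal
operator. For a function $a$ on a totally ordered set,
\[
\Var_r(a)=\sup_{t_0<\dots<t_N}\Big(\sum_{i=1}^N|a(t_i)-a(t_{i-1})|^r\Big)^{1/r}.
\]
The first lemma is the case $p=2$ of the variational Carleson theorem.

\begin{lemma}[\cite{OSTTW}]\label{varcar}
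If $r>2$ and $u\in\A$, then
$\|\Var_r(\xi\mapsto S_\xi u)\|_2\le C_r\|u\|_2$.
\end{lemma}

The second, for the Hilbert transform $H$, originates in \cite{Hunt72}. In this
form it can be found in \cite{Kar,OPR}.

\begin{lemma}\label{hunt}
If $g$ is bounded and supported in an interval $Q$, then for all $t>0$
\[
|\{x\in Q:|Hg(x)|>t\,\M g(x)\}|\le C\e^{-ct}|Q|,
\]
where $C,c>0$ are absolute constants.
\end{lemma}

Fix a Schwartz function $\varphi$ with $\widehat\varphi=1$ on
$[-\frac12,\frac12]$ and $\widehat\varphi=0$ outside $(-1,1)$. Put
$\varphi_\ell=\ell\varphi(\ell\,\cdot)$, and let $B_{\xi,\ell}$ be the multiplier
with symbol $\eta\mapsto\widehat\varphi((\eta-\xi)/\ell)$. There is a constant
$C_0\ge1$ such that, for $V\ge0$ and $|y-x|\le1/\ell$,
\begin{equation}\label{bump}
|\varphi_\ell|*V(y)\le C_0\M V(x),\qquad
|(\varphi_\ell)'|*V(y)\le C_0\ell\,\M V(x).
\end{equation}

\section{The model estimate on the line}\label{SecModel}

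Our data are a function $u\in\A$ and a family $\{g_\xi:\xi\in\R\}\subset\A$,
which we regard as one $\ell^\infty$-valued function. Set
\[
h_\xi=S_\xi g_\xi.
\]
Suppose that $G,V:\R\to[0,\infty]$ are measurable and that, at every point,
\begin{equation}\label{hyp}
\sup_\xi|g_\xi|\le G,\qquad \Var_3(\xi\mapsto S_\xi u)\le V,\qquad
\Var_3(\xi\mapsto h_\xi)\le V.
\end{equation}
For $\lambda>0$, let $E_\lambda$ be the set of $x\in\R$ for which there is a
compact interval $J$ such that
\begin{equation}\label{defE}
|S_Ju(x)|>\lambda\qquad\text{and}\qquad
|h_\xi(x)|>\lambda\quad\text{for all }\xi\in J.
\end{equation}

\begin{proposition}\label{model}
There are absolute constants $c_0,C>0$ such that, for all $\lambda>0$ and
$A\ge2$,
\[
\Big|E_\lambda\cap\Big\{\M G\le\frac{c_0\lambda}{\log A}\Big\}\Big|
\le|\{\M V>A\lambda\}|+\frac{C}{A^2}\,|\{V\ge\lambda/2\}|.
\]
\end{proposition}

The proof is given in Section \ref{SecPfModel}.

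\begin{remark}
No relation between $u$ and $g_\xi$ is assumed. In the application $V$ is
controlled only in $L^2$, while $G$ is controlled in every $L^p$. The point of
the proposition is that a power gain in the terms with $V$ costs only a
logarithm in the term with $G$.
\end{remark}

\section{The Carleson theorem for chains of polyhedra}\label{SecMain}

Let $\theta_1,\dots,\theta_n$ be unit vectors in $\R^d$, and let
$m_1,\dots,m_n:\N\to\R$ be nondecreasing. The sets
\[
P_k=\{\xi\in\R^d:\xi\cdot\theta_j\le m_j(k),\ j=1,\dots,n\}
\]
form a \emph{chain with $n$ faces}, and we write $S^*f=\sup_k|S_{P_k}f|$. Each
$S_{P_k}$ is a product of $n$ half-space multipliers, so it is defined on $L^p$
for $1<p<\infty$.

Denote by $\M_j$ the operator $\M$ acting along the lines parallel to
$\theta_j$. For a weight $0<w<\infty$, let $[w]_p$ be the essential supremum of
the Muckenhoupt $A_p$ characteristics of the restrictions of $w$ to these lines,
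taken over all $j$.

\begin{theorem}\label{main}
For every chain with $n\ge1$ faces the following hold.
\begin{itemize}
\item[(i)] If $1<p<\infty$, $[w]_p<\infty$ and $f\in L^p(\R^d)$, then
\[
\|S^*f\|_{L^p(w)}\le C\|f\|_{L^p(w)},
\]
where $C$ depends only on $n$, $p$ and an upper bound for $[w]_p$.
\item[(ii)] If $|F|<\infty$ and $|f|\le\one_F$, then
\[
|\{S^*f>\lambda\}|\le C_n|F|\cdot
\begin{cases}
\lambda^{-1}\log^{2n-1}(\e/\lambda),&0<\lambda\le1,\\
\exp(-c_n\lambda^{1/n}),&\lambda\ge1.
\end{cases}
\]
\end{itemize}
\end{theorem}

\begin{remark}
For $p\ne2$, no bound can be uniform in the number of faces \cite{FefBall}. The
exponent $1/n$ in (ii) is optimal. Indeed, if $n=d$, $P$ is an orthant and
$f=\one_{[0,1]^d}$, then $|S_Pf(x)|\gtrsim\prod_j\log(1/|x_j|)$ near the origin.
\end{remark}

Theorem \ref{main} is proved by induction on $n$, and we now state the step. In
a \emph{continuous chain} $P(t)$, $t\in\R$, the $m_j$ are increasing
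homeomorphisms of $\R$. Let $P^j(t)$ be the chain obtained by deleting the
$j$-th constraint, so that $P^1(t)=\R^d$ when $n=1$. For $f\in C_c^\infty(\R^d)$
put
\[
S^*f=\sup_t|S_{P(t)}f|,\qquad S_j^*f=\sup_t|S_{P^j(t)}f|,\qquad
\G f=\max_j\M_jS_j^*f.
\]

\begin{proposition}\label{step}
For every continuous chain, every $f\in C_c^\infty(\R^d)$ and every $k\ge0$,
\[
\big\|\one_{\{S^*f>k\,\G f\}}\,S^*f\big\|_2\le C\e^{-ck}\|f\|_2,
\]
where $C$ and $0<c\le1$ depend only on $n$.
\end{proposition}

Both results are proved in Section \ref{SecPfMain}.

\begin{proof}[Proof of Corollary \ref{cortrig}]
Let $R_k=\prod_j[-N_j(k)-\frac12,N_j(k)+\frac12]$. For $a\ge0$ we have
\[
\one_{[-a,a]}(\xi)=\one_{\xi\le a}+\one_{-\xi\le a}-1.
\]
Thus $S_{R_k}$ is a signed sum of $3^d$ multipliers, each belonging to a chain
with at most $d$ faces. By Theorem \ref{main} (i), $\sup_k|S_{R_k}f|$ is bounded
on $L^p(\R^d)$. Integrating (ii) gives
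\begin{equation}\label{rst}
\big\|\sup_k|S_{R_k}f|\big\|_p\lesssim_d(p-1)^{-2d}|F|^{1/p},
\qquad|f|\le\one_F,\quad1<p\le2.
\end{equation}

Choose a Schwartz function $\Phi$ with $|\Phi|\ge1$ on $[0,1]^d$ and with
$\widehat\Phi$ supported in $(-\frac12,\frac12)^d$. For periodic $f$ we have
$S_{R_k}(\Phi f)=\Phi\,s_kf$, which proves the first inequality in
\eqref{torus}. Splitting $\Phi f$ over the unit lattice cubes and using the decay
of $\Phi$, we also obtain \eqref{rst} for $s^*$ on $\T^d$.

The second inequality follows by Yano's argument. Let $F_0=\{|f|\le1\}$, and
$F_i=\{2^{i-1}<|f|\le2^i\}$ for $i\ge1$. With $p=1+(i+2)^{-1}$ we have
$|F_i|^{1/p}\le8(|F_i|+8^{-i})$, and therefore
\[
\|s^*f\|_1\le\sum_{i\ge0}\|s^*(f\one_{F_i})\|_1
\lesssim\sum_{i\ge0}2^i(i+2)^{2d}\big(|F_i|+8^{-i}\big).
\]
To obtain convergence, approximate $f$ by a trigonometric polynomial $g$ and
apply this inequality to a large multiple of $f-g$.
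\end{proof}

\begin{proof}[Proof of Corollary \ref{cormixed}]
The rectangles form a chain with normals $\pm e_j$. The operator
$\mathfrak M=\sum_j\M_j$ is bounded on the iterated Lebesgue space $X$ and on its
dual \cite{RdF}. We use Rubio de Francia's algorithm. For nonzero $f\in X$ and
$g\in X'$, let
\[
\mathcal Rf=\sum_{i\ge0}(2\|\mathfrak M\|_{X\to X})^{-i}\,\mathfrak M^i|f|,
\]
and define $\mathcal R'g$ in the same way on $X'$. Then
$w=\mathcal R'g/\mathcal Rf$ has $[w]_2\lesssim1$. By Cauchy--Schwarz and
Theorem \ref{main} (i),
\[
\int S^*f\,|g|\le\|S^*f\|_{L^2(w)}\|g\|_{L^2(1/w)}
\lesssim\int\mathcal Rf\,\mathcal R'g\lesssim\|f\|_X\|g\|_{X'}.
\]

For the second estimate, fix measurable indices $k_0(x)\le k_1(x)\le\cdots$ in a
finite range, and consider the linear map
$f\mapsto(S_{R_{k_i}}f-S_{R_{k_{i-1}}}f)_i$. By Lemma \ref{varcar} and the
identity \eqref{split} below, it maps $L^2$ to $L^2(\ell^{r_0})$ for every
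$r_0>2$. By Theorem \ref{main}, it maps $L^q$ to $L^q(\ell^\infty)$ for every
$1<q<\infty$. Interpolate, taking $r_0$ close to $2$ and $q$ close to $1$ or to
$\infty$.
\end{proof}

\section{The Walsh theorem}\label{SecWalsh}

For $x=\sum_i x_i2^i$ and $\xi=\sum_i\xi_i2^i$ in $\R_+=[0,\infty)$, written in
binary, put
\[
w_\xi(x)=(-1)^{\sum_i\xi_ix_{-1-i}}.
\]
Replacing the exponentials by tensor products of these functions defines the
Walsh--Fourier transform on $\R_+^d$ and the corresponding multipliers $S_P$.
See \cite{SWS}.

\begin{theorem}\label{walsh}
Let $m_1,\dots,m_d:\N\to\R_+$ be nondecreasing and $P_k=\prod_j[0,m_j(k))$. The
Walsh maximal operator $\sup_k|S_{P_k}f|$ satisfies Theorem \ref{main} (ii) with
$n=d$. It is bounded on $L^p(\R_+^d)$ for $1<p<\infty$, with norm at most
$C_{p,d}$.
\end{theorem}

The proof is in Section \ref{SecPfWalsh}. For $x\in[0,1)$, $w_\xi(x)$ is the
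Walsh--Paley function of index $\lfloor\xi\rfloor$. So if $f$ is supported in
$[0,1)^d$ and the $m_j$ are integers, then on $[0,1)^d$ the $S_{P_k}f$ are the
partial sums of the Walsh series of $f$. Corollary \ref{corwalsh} now follows in
the same way as Corollary \ref{cortrig}, with no need for transference.

\section{Outer measure of the jump tiles}\label{SecOM}

In this section and the next we assume \eqref{hyp}, and fix $A\ge2$ and
$\kappa>0$. A \emph{tile} is a rectangle $T=I_T\times J_T$, where $I_T$ is a
half-open dyadic interval, $J_T$ is a compact interval, and
\[
\kappa\le|I_T||J_T|<2\kappa.
\]
We call $T$ a \emph{jump tile} if $|S_{J_T}u|\ge\frac12$ everywhere on $I_T$, and
$I_T$ meets $\{\M V\le A\}$.

The \emph{tent} with top $T$ consists of the tiles $I\times J$ such that
$I\subset I_T$ and $J\cap J_T\ne\emptyset$. We give it the premeasure $|I_T|$.
For every tile $I\times J$ in this tent we have $|J_T|\le2|J|$, and consequently
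\begin{equation}\label{overlap}
J\cap2J_T\ \text{ contains a closed interval of length }\ |J_T|/2.
\end{equation}
The next lemma bounds the outer measure of the set of jump tiles.

\begin{lemma}\label{cover}
There is a countable family $\mathcal T$ of tiles whose tents contain all the
jump tiles, and which satisfies
\[
\sum_{T\in\mathcal T}|I_T|\le128A^3\,|\{V\ge\tfrac12\}|.
\]
\end{lemma}

\begin{proof}
Since $|S_Ju|\le|J|^{1/2}\|u\|_2$, the lengths $|I_T|$ of the jump tiles are
bounded above. Run through these lengths in decreasing order. At each length,
add to $\mathcal T$ a maximal family of jump tiles that are disjoint from each
other and from those already chosen. The result is a disjoint, hence countable,
family. Every jump tile meets a chosen tile whose time interval is at least as
long, and so belongs to the tent of that tile.

Let $\mathcal N=\sum_{T\in\mathcal T}\one_{I_T}$. For fixed $x$, the intervals
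$J_T$ with $x\in I_T$ are disjoint, and $\xi\mapsto S_\xi u(x)$ changes by at
least $\frac12$ across each of them. Hence $\mathcal N\le8V^3$, and
$\mathcal N=0$ where $V<\frac12$. Moreover $\int_{I_T}V\le A|I_T|$, so $V\le2A$
on at least half of $I_T$. It follows that
\[
\sum_{T\in\mathcal T}|I_T|\le2\int_{\{V\le2A\}}\mathcal N
\le16\,(2A)^3\,|\{V\ge\tfrac12\}|.\qedhere
\]
\end{proof}

\section{Localized estimates}\label{SecLoc}

The first lemma says that a jump at a point persists on a tile.

\begin{lemma}\label{persist}
Let $\kappa=(4C_0A)^{-1}$. Suppose that $|S_Ju(x)|>1$ and $\M V(x)\le A$. If $I$
is the dyadic interval containing $x$ with $\kappa\le|I||J|<2\kappa$, then
$I\times J$ is a jump tile.
\end{lemma}

\begin{proof}
Let $\ell=|J|$, let $\xi$ be the center of $J$, and put
$v(y)=\e^{-2\pi i\xi y}S_Ju(y)$. Then $v=\varphi_\ell*v$ and $|v|\le V$. By
\eqref{bump}, $|v'|\le C_0\ell A$ on $I$. So for $y\in I$ we have
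$|v(y)-v(x)|\le2\kappa C_0A=\frac12$.
\end{proof}

The second lemma finds, in any long enough progression, a frequency at which the
large scales contribute little.

\begin{lemma}\label{generic}
Let $N\ge(2C_0A)^3$ be an integer, let $\ell>0$, and let $\xi_i=\xi_0+i\ell$. If
$\M V(x)\le A$, then $|B_{\xi_i,\ell}h_{\xi_i}(x)|\le\frac12$ for some
$1\le i\le N$.
\end{lemma}

\begin{proof}
The symbol of $B_{\xi_i,\ell}$ vanishes on $(-\infty,\xi_{i-1}]$, so
$B_{\xi_i,\ell}h_{\xi_{i-1}}=0$. By H\"older's inequality, \eqref{hyp} and
\eqref{bump},
\[
\sum_{i=1}^N|B_{\xi_i,\ell}h_{\xi_i}(x)|
\le|\varphi_\ell|*\Big(\sum_{i=1}^N|h_{\xi_i}-h_{\xi_{i-1}}|\Big)(x)
\le C_0N^{2/3}A\le\frac N2.\qedhere
\]
\end{proof}

The third lemma controls the small scales.

\begin{lemma}\label{local}
Let $g\in\A$ and $\xi\in\R$, and let $L$ be an interval of length $1/\ell$. For
all $t,\mu>0$,
\[
\big|\{x\in L:|(1-B_{\xi,\ell})S_\xi g(x)|>t\mu,\ \M g(x)\le\mu\}\big|
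\le C\e^{-c_1t}|L|,
\]
where $C,c_1>0$ are absolute constants.
\end{lemma}

\begin{proof}
By modulation and dilation we may take $\xi=0$ and $\ell=1$. The operator
$\Theta=(1-B_{0,1})S_0$ has the smooth symbol
$m=\one_{(-\infty,0]}(1-\widehat\varphi)$, and $m'$ has compact support. Away
from the origin, the kernel of $\Theta$ is therefore $y^{-1}$ times a Schwartz
function. Setting $g_0=g\one_{3L}$, we get $|\Theta(g-g_0)|\lesssim\M g$ almost
everywhere on $L$.

Next, $\Theta g_0=\frac12(g_0-iHg_0)-B_{0,1}S_0g_0$, and on $L$
\[
|B_{0,1}S_0g_0|\le\|\widehat\varphi\|_1\|g_0\|_1\lesssim\M g.
\]
Thus $|\Theta g|\le|Hg_0|+C\M g$ almost everywhere on $L$. The claim follows
from Lemma \ref{hunt} with $Q=3L$.
\end{proof}

\section{Proof of Proposition \ref{model}}\label{SecPfModel}

By homogeneity we may assume $\lambda=1$. Set
\[
c_0=\frac{c_1}{24},\qquad\mu=\frac{c_0}{\log A},\qquad
E'=E_1\cap\{\M G\le\mu\}\cap\{\M V\le A\}.
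\]
It suffices to show that $|E'|\lesssim A^{-2}|\{V\ge\frac12\}|$.

Take $\kappa=(4C_0A)^{-1}$ and $N=\lceil(2C_0A)^3\rceil$, and let $\mathcal T$ be
the family from Lemma \ref{cover}. For $T\in\mathcal T$ define
\[
\ell_T=\frac{|J_T|}{2N+2},\qquad\Xi_T=\ell_T\Z\cap2J_T.
\]
Since $1/\ell_T\ge|I_T|$, we may fix an interval $L_T\supset I_T$ of length
$1/\ell_T$. Then
\begin{equation}\label{sizes}
\#\Xi_T\le4N+5\lesssim A^3,\qquad
|L_T|\le\frac{2N+2}{\kappa}\,|I_T|\lesssim A^4|I_T|.
\end{equation}

Let $x\in E'$, and let $J$ be as in \eqref{defE}. By Lemma \ref{persist} there is
a jump tile $I\times J$ with $x\in I$. It lies in the tent of some
$T\in\mathcal T$, so $x\in L_T$. By \eqref{overlap}, $J\cap2J_T$ contains a
closed interval of length $(N+1)\ell_T$. Hence $J$ contains $N+1$ consecutive
points of $\Xi_T$. Lemma \ref{generic} gives one of them, say $\xi$, with
$|B_{\xi,\ell_T}h_\xi(x)|\le\frac12$. On the other hand $|h_\xi(x)|>1$, because
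$\xi\in J$. Since also $\M g_\xi\le\M G$, we have shown that
\[
E'\subset\bigcup_{T\in\mathcal T}\ \bigcup_{\xi\in\Xi_T}
\big\{x\in L_T:|(1-B_{\xi,\ell_T})S_\xi g_\xi(x)|>\tfrac12,\
\M g_\xi(x)\le\mu\big\}.
\]
In each set on the right, $\xi$ and $g_\xi$ are fixed. Apply Lemma \ref{local}
with $t=1/(2\mu)$, for which $\e^{-c_1t}=A^{-12}$. By \eqref{sizes} and Lemma
\ref{cover},
\[
|E'|\lesssim A^{-12}\,A^3\,A^4\sum_{T\in\mathcal T}|I_T|
\lesssim A^{-2}\,|\{V\ge\tfrac12\}|.
\]
This proves the proposition.\qed

\section{Proof of Theorem \ref{main}}\label{SecPfMain}

Implied constants in this section may depend on $n$.

\subsection{Proof of Proposition \ref{step}}\label{ssstep}
Put $t_j(\xi)=m_j^{-1}(\xi\cdot\theta_j)$, so that $\xi\in P(t)$ exactly when
$\max_jt_j(\xi)\le t$. Let $\Gamma_j$ be the set of $\xi$ for which $j$ is the
least index attaining this maximum. Write $f_j=S_{\Gamma_j}f$, and let $S^j_a$
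be the multiplier of the half-space $\{\xi\cdot\theta_j\le a\}$. Then
\begin{equation}\label{split}
h(t,x):=S_{P(t)}f(x)=\sum_{j=1}^nS^j_{m_j(t)}f_j(x).
\end{equation}
This is the decomposition of \cite{FefConv,Tev}. As $\widehat f$ is integrable,
every term is jointly continuous in $(t,x)$, and $h(t,x)\to0$ as $t\to-\infty$.

Let $x_0\in\theta_j^\perp$ and let $P$ be any measurable set. The function
$s\mapsto S_Pf(x_0+s\theta_j)$ has Fourier transform
\[
a\mapsto\int_{\theta_j^\perp}(\one_P\widehat f\,)(a\theta_j+\eta)\,
\e^{2\pi ix_0\cdot\eta}\dd\eta.
\]
It therefore belongs to $\A$, and $S_a^j$ acts on it as $S_a$. Define the lower
semicontinuous function
\[
V(x)=\sum_{j=1}^n\Var_3\big(a\mapsto S_a^jf_j(x)\big).
\]
Lemma \ref{varcar}, Fubini's theorem and Plancherel's theorem give
$\|V\|_2\lesssim\|f\|_2$. By \eqref{split}, $\Var_3(h(\cdot,x))\le V(x)$. In
particular $S^*f\le V$, so it is enough to treat large $k$.

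Fix $\lambda>0$ and put $\lambda'=\lambda/(3n)$. Let $E^j$ be the open set of
those $x$ for which there are $a<b$ with
\[
\big|S^j_{m_j(b)}f_j(x)-S^j_{m_j(a)}f_j(x)\big|>\lambda',\qquad
\min_{a\le t\le b}|h(t,x)|>\lambda'.
\]
We claim that $\{S^*f>\lambda\}\subset\bigcup_jE^j$. Indeed, suppose that
$|h(b,x)|>\lambda$, and let $a$ be the largest $t<b$ with $|h(t,x)|=\lambda/2$.
Then $|h(\cdot,x)|\ge\lambda/2$ on $[a,b]$, and $|h(b,x)-h(a,x)|>\lambda/2$. So
one of the $n$ terms in \eqref{split} changes by more than $\lambda'$ between
$a$ and $b$.

On each line parallel to $\theta_j$, apply Proposition \ref{model} to the
restrictions of $V$ and of
\[
u=f_j,\qquad g_\xi=S_{P^j(m_j^{-1}(\xi))}f,\qquad G=S_j^*f.
\]
Here $h_\xi$ is the restriction of $h(m_j^{-1}(\xi),\cdot)$, so \eqref{hyp}
holds, and $E_{\lambda'}$ is the trace of $E^j$ on the line. Define $A$ by
$\log A=c_0k/(6n)$. Then $A\ge2$ for large $k$.

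Let $D=\{S^*f>k\,\G f\}$. At the points of $D$ where $S^*f\le2\lambda$, we have
$\M_jS_j^*f<2\lambda/k=c_0\lambda'/\log A$ for every $j$. Integrating over the
lines and summing in $j$, we find
\[
|D\cap\{\lambda<S^*f\le2\lambda\}|
\le\sum_{j=1}^n|\{\M_jV>A\lambda'\}|+\frac{Cn}{A^2}\,|\{V\ge\lambda'/2\}|.
\]
Now integrate against $\lambda\dd\lambda$. The left side becomes
$\frac38\int_D(S^*f)^2$. By the maximal theorem, the right side is at most a
multiple of $A^{-2}\|V\|_2^2\lesssim A^{-2}\|f\|_2^2$.\qed

\subsection{Reductions}\label{ssred}
By monotone convergence, it is enough to prove Theorem \ref{main} for finite
chains, with uniform bounds. The maximal operator of a finite chain is
continuous on each $L^p$. Replacing $m_j(k)$ by $m_j(k)+k\varepsilon$ and letting
$\varepsilon\downarrow0$, we may assume that the $m_j$ are strictly increasing.
The chain is then part of a continuous chain.

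In (ii) we may take $f\in C_c^\infty$, with $|f|\le1$ and
$F=\operatorname{supp}f$. Indeed, any $f$ with $|f|\le\one_F$ is an $L^2$ limit
of such functions whose supports have measure at most $|F|+o(1)$.

In (i) we may assume that $w$ is bounded above and below. Indeed, the truncation
$w_R=\min(R,\max(w,1/R))$ satisfies $[w_R]_p\lesssim_p[w]_p$ and $w_R\le w+1/R$,
and Fatou's lemma applies as $R\to\infty$.

We now argue by induction on $n$. If $n=1$, then $S_1^*f=|f|$. If $n\ge2$, the
theorem for $n-1$ faces applies to each $S_j^*f$, since by continuity its
supremum may be taken over rational $t$.

\subsection{The distributional inequality}\label{ssdist}
Let $G=S_j^*f$. The weak type $(1,1)$ bound for $\M_j$ gives
\[
|\{\M_jG>2\sigma\}|\lesssim\frac1\sigma\int_{\{G>\sigma\}}G.
\]
For $\sigma\le1$, the inductive hypothesis bounds the last integral by a
multiple of $|F|\log^{2n-2}(\e/\sigma)$. For $\sigma\ge1$, the integral vanishes
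if $n=1$, and is at most a multiple of $|F|\exp(-c'\sigma^{1/(n-1)})$ if $n\ge2$.
By Proposition \ref{step} and Chebyshev's inequality, for every $k>0$,
\[
|\{S^*f>\lambda\}|\le|\{\G f>\lambda/k\}|+C\e^{-2ck}\lambda^{-2}|F|.
\]

If $\lambda\le1$, take $k=c^{-1}\log(\e/\lambda)$ and $\sigma=\lambda/(2k)$. The
first term is $O(\lambda^{-1}\log^{2n-1}(\e/\lambda)|F|)$ and the second is
$O(|F|)$.

If $\lambda\ge1$, take $k=\frac12\lambda^{1/n}$ and $\sigma=\lambda^{1-1/n}$.
Both terms are then $O(\exp(-c_n\lambda^{1/n})|F|)$. This proves (ii).

\subsection{The weighted inequality}
For a small $\vartheta_0>0$, define $q$ and $v$ by
\[
\frac1p=\frac{1-\vartheta_0}q+\frac{\vartheta_0}2,\qquad
w^{1/p}=v^{(1-\vartheta_0)/q}.
\]
As $\vartheta_0\to0$, the exponent $q$ tends to $p$, and $v=w^s$ with $s\to1$.
Apply the self-improvement of the $A_p$ condition on each line. It allows us to
fix $\vartheta_0<\frac12$ and bound $[v]_q$, both in terms of $p$ and $[w]_p$
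only. By the inductive hypothesis and Muckenhoupt's theorem,
$\|\G f\|_{L^q(v)}\lesssim\|f\|_{L^q(v)}$.

For $0\le\vartheta\le1$, let $Y_\vartheta$ be the space with norm
\[
\|g\|_{Y_\vartheta}=\|g\,v^{(1-\vartheta)/q}\|_{p_\vartheta},\qquad
\frac1{p_\vartheta}=\frac{1-\vartheta}q+\frac\vartheta2.
\]
Thus $Y_0=L^q(v)$, $Y_{\vartheta_0}=L^p(w)$ and $Y_1=L^2$. By Proposition
\ref{step}, the sets
\[
\Omega_k=\{(k-1)\,\G f<S^*f\le k\,\G f\},\qquad k=1,2,\dots,
\]
cover $\{S^*f>0\}$ up to a null set. For $0<\vartheta<1$, H\"older's inequality
and the same proposition give
\begin{equation}\label{multineq}
\|S^*f\|_{Y_\vartheta}
\le\sum_{k\ge1}\|k\,\G f\|_{Y_0}^{1-\vartheta}\,
\|\one_{\Omega_k}S^*f\|_2^{\vartheta}
\lesssim_\vartheta\|f\|_{Y_0}^{1-\vartheta}\|f\|_{Y_1}^{\vartheta}.
\end{equation}

Let $Uf(x)=S_{P_{k(x)}}f(x)$ be any linearization of the maximal operator of our
finite chain. By density, \eqref{multineq} holds for $U$ on all of
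$Y_0\cap Y_1$. Hence $U$ maps the real interpolation space
$(Y_0,Y_1)_{\vartheta,1}$ into $Y_\vartheta$, see \cite[\S3.5]{BL}. Use this for
$\vartheta=\vartheta_0/2$ and $\vartheta=3\vartheta_0/2$, and interpolate with
parameters $(\frac12,p)$. By reiteration,
\[
U:(Y_0,Y_1)_{\vartheta_0,p}\longrightarrow
(Y_{\vartheta_0/2},Y_{3\vartheta_0/2})_{1/2,p}.
\]
By \cite[Theorem 5.5.1]{BL}, both spaces equal $L^p(w)$, with equivalence
constants independent of the weight. This proves (i) and completes the proof of
Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{walsh}}\label{SecPfWalsh}

In this section $\A$ and $S_\xi=S_{[0,\xi)}$ refer to the Walsh--Fourier
transform on $\R_+$. Lemma \ref{varcar} holds for Walsh series on $[0,1)$ by Do
and Lacey \cite{DL}. It extends to $\R_+$ if we rescale to $[0,2^i)$, with
$\xi\in2^{-i}\N$, and let $i\to\infty$ using Fatou's lemma. Lemma \ref{cover}
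holds with the same proof. It remains to replace Section \ref{SecLoc}.

\subsection{The local estimate}
Let $\ell$ be a power of two, $\xi\in\ell\Z\cap\R_+$, and $L$ a dyadic interval
of length $1/\ell$. We claim that
\begin{equation}\label{wlocal}
|\{x\in L:|S_\xi g(x)|>t\mu,\ \M g(x)\le\mu\}|\le C\e^{-c_1t}|L|
\end{equation}
for $g\in\A$ and $t,\mu>0$, with absolute constants $C,c_1$.

Let $\E_i$ be the conditional expectation on the dyadic intervals of length
$2^{-i}$. Paley's identity \cite{SWS} reads
\[
S_\xi g=w_\xi\sum_{2^i\ge\ell}\xi_i\,(\E_{i+1}-\E_i)(w_\xi g),
\]
where $\xi_i\in\{0,1\}$ are the digits of $\xi$. So on $L$, $|S_\xi g|$ is the
modulus of a martingale transform of $w_\xi g\one_L$.

We may assume that the average of $|g|$ on $L$ is at most $\mu$, since otherwise
the set in \eqref{wlocal} is empty. Stop the martingale at the maximal dyadic
subintervals of $L$ on which this average exceeds $\mu$. The stopped martingale
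is bounded by $2\mu$, and it agrees with the original one where $\M g\le\mu$. Its
transform has mean zero on $L$ and dyadic BMO norm $O(\mu)$. The John--Nirenberg
inequality gives \eqref{wlocal}.

\subsection{The model estimate}
We prove Proposition \ref{model} in the Walsh setting. Take $\lambda=1$, and let
$\mu$ and $E'$ be as in Section \ref{SecPfModel}. Apply Lemma \ref{cover} with
$\kappa=\frac14$. For $T\in\mathcal T$, let $\ell_T$ be the power of two with
$|J_T|/4<\ell_T\le|J_T|/2$, and put
\[
\Xi_T=\ell_T\Z\cap2J_T\cap\R_+.
\]
Let $L_T\supset I_T$ be the dyadic interval of length $1/\ell_T$. Then
$\#\Xi_T\le9$ and $|L_T|\le16|I_T|$.

Let $x\in E'$, with $J$ as in \eqref{defE}. Cut $J$ at its point that is a
multiple of the highest power of two, or at $0$ if $0\in J$. Up to an endpoint,
each nondegenerate piece lies in a dyadic interval of less than twice its length.
One of the pieces, say $J'$, has $|S_{J'}u(x)|>\frac12$.

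A function with Walsh spectrum in a dyadic interval of length $2^i$ has constant
modulus on the dyadic intervals of length $2^{-i}$. So if $I\ni x$ is dyadic and
$\frac14\le|I||J'|<\frac12$, then $I\times J'$ is a jump tile. It lies in the
tent of some $T\in\mathcal T$. By \eqref{overlap}, $J'$ contains a point
$\xi\in\Xi_T$, and then $|S_\xi g_\xi(x)|>1$. Applying \eqref{wlocal} with
$t=1/\mu$ to each pair $(T,\xi)$, we obtain
\[
|E'|\lesssim A^{-24}\sum_{T\in\mathcal T}|I_T|
\lesssim A^{-2}\,|\{V\ge\tfrac12\}|.
\]

\subsection{Iteration}
Consider the chains $P(t)$, $t\ge0$, defined by constraints $\xi_j<m_j(t)$ on $n$
of the $d$ coordinates, where the $m_j$ are increasing homeomorphisms of $\R_+$.
In place of $C_c^\infty$, use dyadic step functions with bounded support. Their
transforms are bounded and have bounded support.

It follows that $h(t,x)$ is continuous in $t$, with $h(0,x)=0$. Moreover, the
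functions $h(t,\cdot)$, $V$, $S_j^*f$ and the indicators of the sets $E^j$ are
constant on dyadic cubes of a fixed size, and so are measurable. Subsections
\ref{ssstep}, \ref{ssred} and \ref{ssdist} now apply as written, and give the
distributional inequality for $n=d$.

That inequality implies restricted weak type $(p,p)$ for every $1<p<\infty$. The
Marcinkiewicz interpolation theorem gives the strong type bounds.\qed

\end{document}
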